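\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
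\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title[The cubic moment of symmetric square $L$-functions]
{The cubic moment of symmetric square $L$-functions of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the cubic moment of symmetric square $L$-functions over the
newforms of fixed even weight $k\geq4$, prime level $q$ and quadratic
nebentypus. There is no average over the weight or the level. The main term
is the one predicted by the recipe of Conrey, Farmer, Keating, Rubinstein and
Snaith, and the error term is $O(q^{-1/4+\ve})$. The same argument evaluates a
mixed moment with $GL(3)\times GL(2)$ $L$-functions and gives simultaneous
non-vanishing. Both problems are reduced to a shifted convolution of $GL(2)$
coefficients with Zagier's $L$-series.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
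\tableofcontents

\section{Introduction}\label{sec:intro}

Moments of central values are predicted very precisely for every natural
family of $L$-functions \cite{CFKRS}, but few cases are known when the degree
exceeds two. This paper concerns a family of degree three, the symmetric
squares of holomorphic newforms of large level.

The standard example with the same symplectic symmetry is the family of
quadratic Dirichlet characters of conductor about $X$. Its cubic moment was
found by Soundararajan \cite{Sound}. The error term was lowered by
Diaconu--Goldfeld--Hoffstein \cite{DGH}, and for the smoothed moment Young
\cite{Young} reached a saving of $X^{1/4-\ve}$. For symmetric squares in the
weight aspect, Khan \cite{Khan} treated the twisted second moment and
Das--Khan \cite{DK} the third moment, both with an additional average over the
weight. In the level aspect, Iwaniec--Michel \cite{IM} bounded the second
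moment with the strength of the Lindel\"of hypothesis, for square-free level
and trivial nebentypus.

More is known for real nebentypus. Fix an even integer $k\geq4$. Let
$q\equiv1\pmod 4$ be prime, let $\chi=(\frac{\cdot}{q})$, and let $\cH$ be the
basis of normalized newforms of $S_k(q,\chi)$. Put
\begin{equation}
  \cM_m=\sum_{f\in\cH}\omega_fL(1/2,\sym^2f)^m,\qquad
  \omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle},
\end{equation}
so that $\cM_0=1+o(1)$. Both the size of $\cH$ and the conductor of $\sym^2f$
are of order $q$. Blomer \cite{Blomer} obtained asymptotic formulas for
$\cM_1$ and $\cM_2$, and showed that a positive proportion of the central
values are non-zero. Recently Liu \cite{Liu} evaluated the mixed moment of one
symmetric square and one adjoint square $L$-function in this family. Blomer's
second moment and the convexity bound give
\begin{equation}\label{eq:old}
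  \cM_3\ll q^{1/4+\ve},
\end{equation}
while the expected order of $\cM_3$ is $(\log q)^6$. To our knowledge no
asymptotic formula for $\cM_3$ has appeared.

Our first theorem supplies one, with shifts. Write
$\Gamma_\bbR(s)=\pi^{-s/2}\Gamma(s/2)$, $\Gamma_\bbC(s)=2(2\pi)^{-s}\Gamma(s)$,
and
\[
  \gamma(s)=\Gamma_\bbR(s+1)\Gamma_\bbC(s+k-1),\qquad
  X(z)=q^{-z}\frac{\gamma(1/2-z)}{\gamma(1/2+z)}.
\]
For $\al=(\al_1,\al_2,\al_3)$ let
\begin{equation}\label{eq:Z}
  Z(\al;\chi)=\frac{L(3/2+\al_1+\al_2+\al_3,\chi)}{\zeta(3+2\al_1+2\al_2+2\al_3)}
  \prod_{1\leq i\leq j\leq3}\zeta(1+\al_i+\al_j).
\end{equation}
For $S\subset\{1,2,3\}$, let $\al^S$ be obtained from $\al$ by changing the
sign of $\al_j$ for each $j\in S$.

\begin{theorem}\label{thm:cubic}
Let $B>0$, and suppose that $|\Re\al_j|\leq B/\log q$ and $|\Im\al_j|\leq B$.
Then
\begin{equation}\label{eq:main}
  \sum_{f\in\cH}\omega_f\prod_{j=1}^3L(1/2+\al_j,\sym^2f)
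  =\sum_{S\subset\{1,2,3\}}Z(\al^S;\chi)\prod_{j\in S}X(\al_j)
  +O_{k,B,\ve}(q^{-1/4+\ve}),
\end{equation}
the poles of the individual terms on the right cancelling in the sum. In
particular,
\begin{equation}\label{eq:central}
  \cM_3=P_\chi(\log q)+O_{k,\ve}(q^{-1/4+\ve}),
\end{equation}
where the polynomial $P_\chi$ determined by \eqref{eq:main} has degree six,
bounded coefficients, and leading coefficient $L(3/2,\chi)/(2880\,\zeta(3))$.
\end{theorem}

\begin{remark}
The main term of \eqref{eq:main} is what the recipe of \cite{CFKRS} produces
for this family, and the saving is the same as in \cite{Young}. The bound
$\cM_4\ll q^\ve$ would by itself recover the convexity bound for every
$f\in\cH$. We make no claim about $\cM_4$, nor about weight two or odd weight.
\end{remark}

Two of the three factors in \eqref{eq:main} form the Rankin--Selberg
convolution of $\sym^2f$ with an Eisenstein series, and this series may be
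replaced by a cusp form. Let $g$ be a normalized Hecke cusp form of weight $k'$
for $SL_2(\bbZ)$. The root number of $L(s,\sym^2f\otimes g)$ is $i^{k'}$ if
$k'\geq2k$, and $-i^{k'}$ otherwise (see \S\ref{sec:thm2}).

\begin{theorem}\label{thm:mixed}
Suppose that this root number is $+1$. Let $C_0$ be Euler's constant, and let
\[
  h(z)=L(1,\sym^2g)\,L(1+z,g)\,\frac{L(3/2+z,\chi)}{\zeta(3+2z)}.
\]
Then
\begin{multline}\label{eq:mixed}
  \sum_{f\in\cH}\omega_fL(1/2,\sym^2f)L(1/2,\sym^2f\otimes g)\\
  =h(0)\Big(\log q+2\frac{\gamma'}{\gamma}(1/2)+4C_0\Big)+2h'(0)
  +O_{k,g,\ve}(q^{-1/4+\ve}).
\end{multline}
In particular, for every large prime $q\equiv1\pmod4$ there is an $f\in\cH$
for which both central values are non-zero.
\end{theorem}

We apply an approximate functional equation only to the factor of degree six.
The remaining factor is handled by an exact formula for the twisted first
moment in terms of Zagier's series $\cL_D(s)$. Such formulas go back to Zagier
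\cite{Zagier}. Balkanova--Frolenkov derived one from the Petersson formula
\cite{BF1}, and combined it with an approximate functional equation to study a
second moment \cite{BF2}; we follow them in both respects. What makes the cubic
moment accessible is the local computation at $q$, which confines Zagier's sum
to two residue classes modulo $q$. The off-diagonal then consists essentially
of the single sum
\[
  \frac1q\sum_{n\asymp q}\tau(n)\cL_{q\pm4n}(1/2),
\]
where $\tau$ is the divisor function. Here the Voronoi formula and the bound
for Sali\'e sums save $q^{1/4}$.

\begin{remark}
Four of the eight main terms in \eqref{eq:main} come from the off-diagonal, as
infinite sums of singular series times hypergeometric integrals. We do not
evaluate these sums directly. We determine only how they depend on $q$, and
then identify them from the symmetry of the moment in $\al_1,\al_2,\al_3$.
\end{remark}

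The symbols $\ve$ and $A$ denote a small and a large positive constant, whose
values can change from line to line. Implied constants may depend on
$\ve,A,B,k,g$ and on the order of a derivative, and $q$ is assumed large.
Section \ref{sec:prelim} contains the background material. The twisted first
moment is computed in Section \ref{sec:first}, and the shifted convolution sum
is estimated in Section \ref{sec:shifted}. The two theorems are proved in
Sections \ref{sec:thm1} and \ref{sec:thm2}.

\section{Preliminaries}\label{sec:prelim}

Until the end of the proof we keep the shifts away from the poles of $Z$.

\begin{definition}\label{def:adm}
A triple $\al$ is \emph{admissible} if $\Re\al_j\ll1/\log q$ and
$\Im\al_j\ll1$, and the nine numbers $\al_j$ and $\al_i\pm\al_j$ ($i<j$) have
modulus at least $1/\log q$.
\end{definition}

\subsection{Symmetric square $L$-functions}

Let $\lambda_f(n)$ be the Hecke eigenvalues of $f\in\cH$, normalized so that
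$\lambda_f(n)\ll n^\ve$ by Deligne's theorem. We have $|\lambda_f(q)|=1$, and
$\lambda_f(n^2)$ is real if $q\nmid n$. The Petersson formula
\cite[Proposition 14.5]{IK} reads
\begin{equation}\label{eq:Pet}
  \sum_{f\in\cH}\omega_f\overline{\lambda_f(m)}\lambda_f(n)
  =\delta_{m,n}+2\pi i^{k}\sum_{q|c}\frac{S_\chi(m,n;c)}{c}
  J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{c}\Big),
\end{equation}
where $S_\chi(m,n;c)=\sum^*_{x\,(c)}\chi(x)e((mx+n\bar x)/c)$.

Write $L_f(s)=L(s,\sym^2f)=\prod_pL_p(p^{-s})$. Then
\[
  L_p(T)=\frac{1}{1-T^2}\sum_{j\geq0}\lambda_f(p^{2j})T^j\quad(p\neq q),\qquad
  L_q(T)=\frac1{(1-\lambda_f(q)^2T)(1-\lambda_f(q)^{-2}T)}.
\]
Put $\kappa(n)=2$ if $q|n$, and $\kappa(n)=1$ otherwise. Expanding
$(1-T^2)L_q(T)$, we get
\begin{equation}\label{eq:series}
  L_f(s)=\zeta(2s)\sum_{n\geq1}\frac{\kappa(n)\Re\lambda_f(n^2)}{n^s},
  \qquad \Re s>1.
\end{equation}
No $f\in\cH$ has complex multiplication, because no imaginary quadratic field
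has discriminant dividing $q$. By Gelbart--Jacquet \cite{GJ} (see also
\cite{Blomer}), $\sym^2f$ is cuspidal on $GL(3)$, and $q^{s/2}\gamma(s)L_f(s)$
is entire and invariant under $s\mapsto1-s$. Thus
$L_f(1/2+\al_j)\ll q^{1/4+\ve}$ by convexity.

\begin{lemma}\label{lem:product}
For $p\neq q$,
\[
  L_p(T_1)L_p(T_2)=\frac{1}{(1-T_1^2)(1-T_1T_2)(1-T_2^2)}
  \sum_{i,j\geq0}\sum_{\delta=0}^1\chi(p)^\delta\lambda_f(p^{2(i+j+\delta)})
  T_1^{i+\delta}T_2^{j+\delta}.
\]
\end{lemma}

\begin{proof}
Use the Hecke relation
$\lambda_f(p^{2a})\lambda_f(p^{2b})=\sum_{l=0}^{2\min(a,b)}\chi(p)^l
\lambda_f(p^{2(a+b-l)})$. Write $l=2m+\delta$, $a=i+m+\delta$ and
$b=j+m+\delta$, and sum over $m\geq0$.
\end{proof}

\subsection{Zagier's $L$-series}

For $D=b^2-4m$ with $b,m\in\bbZ$, let
\begin{equation}\label{eq:nu}
  \nu_c(D)=\frac1c\sums_{x\,(c)}\sum_{y\,(c)}e\Big(\frac{x(y^2+by+m)}{c}\Big),
  \qquad \cL_D(s)=\zeta(2s)\sum_{c\geq1}\frac{\nu_c(D)}{c^s}.
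\end{equation}
By orthogonality, $\sum_{d|c}\nu_d(D)$ is the number of $y\pmod{2c}$ with
$y^2\equiv D\pmod{4c}$. So $\nu_c(D)$ depends only on $c$ and $D$, it is
multiplicative in $c$, and $\cL_D(s)$ is the series of
\cite[Proposition 3]{Zagier}. By that proposition, $\cL_0(s)=\zeta(2s-1)$, and
\begin{equation}\label{eq:Zagier}
  \cL_D(s)=L(s,\chi_{D_0})\sum_{d|t}\mu(d)\chi_{D_0}(d)d^{-s}\sigma_{1-2s}(t/d)
\end{equation}
if $D=D_0t^2$, where $t\geq1$ and $D_0$ is a fundamental discriminant or $1$.
Let $\fa=0$ for $D>0$ and $\fa=1$ for $D<0$. Then
$|D|^{s/2}\Gamma_\bbR(s+\fa)\cL_D(s)$ is invariant under $s\mapsto1-s$, and it
has at most simple poles at $0$ and $1$. For $s=\sigma+it$ in a compact subset
of $\{\sigma>0\}\setminus\{1\}$, convexity gives
\begin{equation}\label{eq:conv}
  \cL_D(s)\ll|D|^{\max(0,1-\sigma)/2+\ve}.
\end{equation}
From the Euler factors of $\cL_D(s)/\zeta(2s)$ and quadratic reciprocity we
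read off
\begin{equation}\label{eq:nuprop}
  \nu_c(qD)=\chi(c)\nu_c(D)\quad(q\nmid c),\qquad
  |\nu_c(qv^2)|+|\nu_c(v^2)|\ll c^\ve|v|\quad(v\neq0).
\end{equation}

For $z=\pm\al_3$ define
\begin{gather*}
  H(w)=e^{w^2}\Big(1-\frac{w^2}{z^2}\Big)\Big(1-\frac{w^2}{(1/2+z)^2}\Big)
  \Big(1-\frac{w^2}{(1/2-z)^2}\Big),\\
  U_z(y)=\frac1{2\pi i}\int_{(2)}\zeta(1+2z+2w)
  \frac{\Gamma_\bbR(1/2+z+w+\fa)}{\Gamma_\bbR(1/2+z+\fa)}y^{-w}H(w)\frac{dw}{w}.
\end{gather*}
The zeros of $H$ remove the polar terms from the approximate functional
equation \cite[\S5.2]{IK}. Hence, for every $D\neq0$,
\begin{equation}\label{eq:AFED}
  \cL_D(1/2+\al_3)=\sum_{c}\frac{\nu_c(D)}{c^{1/2+\al_3}}
  U_{\al_3}\Big(\frac c{\sqrt{|D|}}\Big)
  +\frac{\eta_D}{|D|^{\al_3}}\sum_{c}\frac{\nu_c(D)}{c^{1/2-\al_3}}
  U_{-\al_3}\Big(\frac c{\sqrt{|D|}}\Big),
\end{equation}
where $\eta_D=\Gamma_\bbR(1/2-\al_3+\fa)/\Gamma_\bbR(1/2+\al_3+\fa)$ depends on
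$D$ only through its sign. Moving the contour to $\Re w=-1$ or to $\Re w=A$
gives
\begin{equation}\label{eq:U}
  U_z(y)=\zeta(1+2z)+O(q^\ve\min(1,y)),\qquad
  y^jU_z^{(j)}(y)\ll q^\ve(1+y)^{-A}.
\end{equation}

\subsection{The Voronoi formula}

Let $a(n)$ denote either $\lambda_g(n)$ or
\[
  \tau(n)=\sum_{n_1n_2=n}n_1^{-\al_1}n_2^{-\al_2}.
\]
For $(b,c)=1$ and $F\in C_c^\infty(0,\infty)$ we have
\begin{multline}\label{eq:Vor}
  \sum_na(n)e\Big(\frac{bn}c\Big)F(n)=\int F(x)R_c(x)\,dx\\
  +\frac1c\sum_\pm\sum_{m\geq1}a(m)e\Big(\mp\frac{\bar bm}c\Big)
  \int F(x)\Big(\frac mx\Big)^{\theta}\cJ_\pm\Big(\frac{4\pi\sqrt{mx}}c\Big)dx .
\end{multline}
In the cuspidal case $R_c=0$, $\theta=0$, $\cJ_+=2\pi i^{k'}J_{k'-1}$ and
$\cJ_-=0$; see \cite[Appendix A]{KMV}. For $a=\tau$, the formula is equivalent
to the functional equation of the Estermann function \cite[Lemma 3.7]{Mot}. In
that case $\theta=(\al_1+\al_2)/2$,
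\[
  R_c(x)=\sum_{\{i,j\}=\{1,2\}}\zeta(1-\al_i+\al_j)c^{-1+\al_i-\al_j}x^{-\al_i}
\]
is a sum of two terms, and with $\beta=\al_1-\al_2$ we have
$\cJ_+=\pi(J_{-\beta}-J_\beta)/\sin(\pi\beta/2)$ and
$\cJ_-=4\cos(\pi\beta/2)K_\beta$. All we need about the kernels is that each
of them can be written for $z>0$ as
\begin{equation}\label{eq:Bessel}
  z^{-1/2}\big(e^{iz}h_+(z)+e^{-iz}h_-(z)\big),\qquad z^jh_\pm^{(j)}(z)\ll1.
\end{equation}

\subsection{A Bessel integral}

For $\xi\in\bbR$ and $1/2<\sigma<k$, put
\[
  \Phi_s(\xi)=i^k(4\pi)^s\int_0^\infty J_{k-1}(y)\cos(\xi y)y^{-s}\,dy .
\]
The Weber--Schafheitlin formula \cite[\S13.4]{Watson} gives
\begin{equation}\label{eq:Phi1}
  \Phi_s(1)=(4\pi)^s2^{s-1}\cos\Big(\frac{\pi s}2\Big)
  \frac{\Gamma(k-s)\Gamma(s-1/2)}{\sqrt\pi\,\Gamma(k-1+s)}.
\end{equation}

\begin{lemma}\label{lem:Phi}
Let $\rho=\min(|\xi-1|,|\xi+1|)>0$. Then $\Phi_s(\xi)$ continues
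holomorphically to $\sigma<k$. Locally uniformly in $s$,
\[
  \Phi_s^{(j)}(\xi)\ll
  \begin{cases}
    \rho^{\sigma-k-j}, & \rho\geq1,\\
    \rho^{\min(0,\sigma-1/2)-j-\ve}, & \rho\leq1.
  \end{cases}
\]
\end{lemma}

\begin{proof}
Split the integral smoothly into the ranges $y\ll1$ and $y\asymp Y$, where
$Y=1,2,4,\dots$. In the first range $J_{k-1}(y)y^{-s}$ is $y^{k-1-s}$ times a
smooth function, so its contribution to $\Phi_s^{(j)}(\xi)$ is
$O((1+|\xi|)^{\sigma-k-j})$. The function $J_{k-1}$ has the form
\eqref{eq:Bessel}. By partial integration, the range $y\asymp Y$ therefore
contributes $O(Y^{1/2-\sigma+j}(1+Y\rho)^{-A})$. Now sum over $Y$.
\end{proof}

\section{The twisted first moment}\label{sec:first}

Let $q\nmid\ell$. For $q|c$ and $t\in\bbZ$, define
\[
  G(t;c)=\frac1c\sum_{n\,(c)}\kappa(n)S_\chi(\ell^2,n^2;c)e\Big(\frac{nt}c\Big).
\]

\begin{lemma}\label{lem:G}
Let $E=t^2-4\ell^2$. Then $G(t;qc)=q^{1/2}\nu_c(E/q)$ if $q|E$, and
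$G(t;qc)=0$ otherwise.
\end{lemma}

\begin{proof}
Open the Kloosterman sum and replace $n$ by $xn$. This gives
\[
  G(t;c)=\frac1c\sums_{x\,(c)}\chi(x)\sum_{n\,(c)}\kappa(n)
  e\Big(\frac{x(n^2+tn+\ell^2)}c\Big).
\]
By the Chinese remainder theorem,
$G(t;q^jc')=\chi(c')\nu_{c'}(E)G(t;q^j)$ for $q\nmid c'$. In view of
\eqref{eq:nuprop}, it is enough to treat the modulus $q^j$ with $j\geq1$.

Write $\kappa(n)=1+\mathbf 1_{q|n}$. If $q|n$, then $n^2+tn+\ell^2$ is a
non-zero square modulo $q$. Hence $\mathbf 1_{q|n}$ contributes $q^{-1/2}$ to
$G(t;q^j)$ when $j=1$, and nothing when $j\geq2$. For the other term we
complete the square and use $\sum_{n\,(q^j)}e(xn^2/q^j)=\chi(x)^jq^{j/2}$. Its
contribution is
\begin{equation}\label{eq:Gq}
  q^{-j/2}\sums_{x\,(q^j)}\chi(x)^{j+1}e\Big(-\frac{\bar4xE}{q^j}\Big).
\end{equation}
For $j=1$ this is $q^{1/2}\mathbf 1_{q|E}-q^{-1/2}$, and the claim follows. For
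$j\geq2$ it vanishes unless $q|E$. The same evaluation of the Gauss sum gives
\[
  \nu_{q^i}(D)=q^{-i/2}\sums_{x\,(q^i)}\chi(x)^ie\Big(-\frac{\bar4xD}{q^i}\Big),
\]
so \eqref{eq:Gq} equals $q^{1/2}\nu_{q^{j-1}}(E/q)$ when $q|E$.
\end{proof}

The next formula is of Zagier's type. We prove it in full, since its exact
normalization is needed.

\begin{proposition}\label{prop:first}
Let $q\nmid\ell$, $|\Re z|<1/4$, $z\neq0$ and $s=1/2+z$. Then
\begin{multline}\label{eq:first}
  \sum_{f\in\cH}\omega_f\lambda_f(\ell^2)L_f(s)
  =\frac{\zeta(1+2z)}{\ell^{1/2+z}}+X(z)\frac{\zeta(1-2z)}{\ell^{1/2-z}}\\
  +\frac{q^{-z}}{\ell^{1/2-z}}\sum_{v\neq0}\cL_{qv^2+4v\ell}(s)\,
  \Phi_s\Big(1+\frac{qv}{2\ell}\Big).
\end{multline}
\end{proposition}

\begin{proof}
First let $2<\sigma<3$, and insert \eqref{eq:series}. Complex conjugation of
the coefficients permutes $\cH$ and preserves $\omega_f$ and
$\lambda_f(\ell^2)$, so the real part can be dropped. By \eqref{eq:Pet}, the
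left side of \eqref{eq:first} is $\zeta(2s)\ell^{-s}$ plus
\[
  \pi i^k\zeta(2s)\sum_{q|c}\frac1c\sum_{n\in\bbZ}\kappa(n)S_\chi(\ell^2,n^2;c)\phi_c(n),
  \qquad \phi_c(x)=|x|^{-s}J_{k-1}\Big(\frac{4\pi\ell|x|}c\Big).
\]
Here $\phi_c$ is continuous with $\phi_c(0)=0$, since $k-1>\sigma$. The double
sum converges absolutely by the trivial bound for $S_\chi$. We have
\[
  \pi i^k\widehat{\phi_c}(t/c)=\tfrac12c^{1-s}\ell^{s-1}\Phi_s(t/2\ell),
\]
which is summable over $t\in\bbZ$ by Lemma \ref{lem:Phi}. Poisson summation
modulo $c$ and Lemma \ref{lem:G} therefore turn the double sum into
\[
  \frac{\ell^{s-1}}2\sum_{t\in\bbZ}\Phi_s\Big(\frac t{2\ell}\Big)\zeta(2s)
  \sum_{q|c}\frac{G(t;c)}{c^s}
  =\frac{q^{1/2-s}\ell^{s-1}}2\sum_{t\equiv\pm2\ell\,(q)}
  \cL_{(t^2-4\ell^2)/q}(s)\Phi_s\Big(\frac t{2\ell}\Big).
\]
The two residue classes are distinct and contribute equally, so we take
$t=2\ell+qv$ and multiply by two. By \eqref{eq:Phi1} and the functional
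equation of $\zeta$,
\begin{align*}
  \zeta(2s-1)\Phi_s(1)
  &=2(2\pi)^{3s-2}\cos\Big(\frac{\pi s}2\Big)
  \frac{\Gamma(1-s)\Gamma(k-s)}{\Gamma(k-1+s)}\zeta(2-2s)\\
  &=\frac{\gamma(1-s)}{\gamma(s)}\zeta(2-2s).
\end{align*}
Thus $v=0$ gives the second term of \eqref{eq:first}. For $v\neq0$ we have
$t\neq\pm2\ell$. By \eqref{eq:conv} and Lemma \ref{lem:Phi}, the terms are
$O_{q,\ell}(|v|^{\max(\sigma,1)-k+\ve})$, locally uniformly for $0<\sigma<3$
and $s\neq1$. The proposition follows by analytic continuation.
\end{proof}

\section{A shifted convolution sum}\label{sec:shifted}

\begin{lemma}\label{lem:Salie}
For every monic quadratic $P\in\bbZ[y]$ and every $m\in\bbZ$,
\[
  \frac1c\sums_{x\,(c)}\sum_{y\,(c)}e\Big(\frac{xP(y)+m\bar x}c\Big)
  \ll c^\ve(m,c)^{1/2},
\]
uniformly in $P$.
\end{lemma}

\begin{proof}
The sum factors over the prime powers dividing $c$, with $m$ multiplied by a
unit in each factor. So let $c=p^j$, and assume that $P(y)=y^2+by+m_0$ with
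$b\in\{0,1\}$. For odd $p$ we evaluate the Gauss sum in $y$. This leaves
$c^{-1/2}$ times a unimodular constant times a Kloosterman or Sali\'e sum with
second argument $m$. Such a sum is $O(c^{1/2}(m,c)^{1/2})$ by the classical
bounds of Weil and Sali\'e \cite[Chapters 11 and 12]{IK}. For $p=2$ we may
assume $j\geq3$. The sum over $y$ vanishes if $b=1$. If $b=0$, it is
$c^{1/2}e(xm_0/c)$ times a bounded function of $x$ modulo $8$. Expanding this
function in additive characters leads to eight Kloosterman sums, which satisfy
the same bound.
\end{proof}

Let $v\neq0$ and $d\geq1$ be integers, and put $u=vd$ and $D(x)=qv^2+4ux$. For
$\{i,j\}=\{1,2\}$ and $z=\pm\al_3$, define
\begin{equation}\label{eq:SS}
  \fS_i(z)=\zeta(1+2z)\zeta(1-\al_i+\al_j)\sum_{c\geq1}
  \frac{\nu_c(qv^2)}{c^{1/2+z}}\Big(\frac c{(c,u)}\Big)^{-1+\al_i-\al_j}.
\end{equation}
By \eqref{eq:nuprop} the series converges absolutely, and
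$\fS_i(z)\ll|v|\,|qu|^\ve$. Set $M(x)=0$ if $a=\lambda_g$. If $a=\tau$, set
\begin{equation}\label{eq:M}
  M(x)=\sum_{i=1}^2x^{-\al_i}\Big(\fS_i(\al_3)
  +\eta_{D(x)}|D(x)|^{-\al_3}\fS_i(-\al_3)\Big).
\end{equation}

\begin{proposition}\label{prop:shifted}
Let $N,\Delta,Y>0$ satisfy $Y\ll\min(N,\Delta/|u|)$. Let $F$ be smooth with
$F^{(j)}\ll Y^{-j}$, and supported in an interval of length $O(Y)$ on which
$x\asymp N$ and $|D(x)|\asymp\Delta$. Then, with $\Xi=q|u|(N+\Delta+Y^{-1})$,
\[
  \sum_na(n)\cL_{D(n)}(1/2+\al_3)F(n)
  =\int F(x)M(x)\,dx+O\big(\Xi^\ve\Delta^{3/4}(N/Y)^{1/2}\big).
\]
\end{proposition}

\begin{proof}
We first show that, for every $c\geq1$,
\begin{equation}\label{eq:onec}
  \sum_na(n)\nu_c(D(n))F(n)=\nu_c(qv^2)\int F(x)R_{c/(c,u)}(x)\,dx
  +O\big((c\,\Xi)^\ve c\,(N/Y)^{1/2}\big).
\end{equation}
Let $P$ be a monic quadratic polynomial of discriminant $qv^2$. Put
$c_0=(c,u)$, $c=c_0c_1$ and $u=c_0u_1$. By \eqref{eq:nu},
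\[
  \nu_c(D(n))=\frac1c\sums_{b\,(c)}\sum_{y\,(c)}
  e\Big(\frac{bP(y)}c\Big)e\Big(-\frac{bu_1n}{c_1}\Big).
\]
Apply \eqref{eq:Vor} with modulus $c_1$. Its first term does not depend on
$b$, and it gives the main term of \eqref{eq:onec}. In the dual terms, the sum
over $b$ and $y$ is the one in Lemma \ref{lem:Salie} with $\pm c_0m\bar u_1$ in
place of $m$. It is therefore $O(c^\ve c_0^{1/2}(m,c_1)^{1/2})$. By
\eqref{eq:Bessel} and partial integration, the integral is
\[
  \ll(m\,\Xi)^\ve\,Y\Big(\frac{\sqrt{mN}}{c_1}\Big)^{-1/2}
  \Big(1+\frac m{M_0}\Big)^{-A},\qquad M_0=\frac{c_1^2N}{Y^2}.
\]
So the dual terms contribute
\[
  \ll(c\,\Xi)^\ve c_0^{1/2}c_1^{-1/2}YN^{-1/4}M_0^{3/4}
  =(c\,\Xi)^\ve c_0^{1/2}c_1(N/Y)^{1/2},
\]
which proves \eqref{eq:onec}.

Now insert \eqref{eq:AFED}. On the support of $F$, the sign of $D(x)$ is
constant and $D'/D\ll Y^{-1}$. By \eqref{eq:U}, the two functions
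\[
  F(x)U_{\al_3}\big(c/\sqrt{|D(x)|}\big),\qquad
  F(x)|D(x)|^{-\al_3}U_{-\al_3}\big(c/\sqrt{|D(x)|}\big)
\]
satisfy the hypotheses on $F$ up to the factor $\Xi^\ve(1+c/\sqrt\Delta)^{-A}$.
Hence the errors from \eqref{eq:onec} add up to
\[
  \ll\Xi^\ve(N/Y)^{1/2}\sum_cc^{1/2+\ve}(1+c/\sqrt\Delta)^{-A}
  \ll\Xi^\ve\Delta^{3/4}(N/Y)^{1/2}.
\]
In the main terms we replace $U_z$ by $\zeta(1+2z)$, which produces
$\int F(x)M(x)\,dx$. By \eqref{eq:nuprop} and \eqref{eq:U}, this costs
\[
  \ll\Xi^\ve Y|v|\sum_c\frac{(c,u)}{c^{3/2-\ve}}\min\Big(1,\frac c{\sqrt\Delta}\Big)
  \ll\Xi^\ve Y|v|\Delta^{-1/4}\ll\Xi^\ve\Delta^{3/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:cubic}}\label{sec:thm1}

Let $\cM(\al)$ be the left side of \eqref{eq:main}. We assume that $\al$ is
admissible until \S\ref{subsec:end}.

\subsection{The diagonal terms}\label{subsec:diag}

As in Hughes--Young \cite{HY}, we use a weight function that vanishes at the
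unwanted poles. Let
\[
  Q(w)=e^{w^2}\prod_\beta\Big(1-\frac{w^2}{\beta^2}\Big)
  \prod_{j=1}^2\frac{\gamma(1/2+\al_j+w)}{\gamma(1/2+\al_j)},\qquad
  V(y)=\frac1{2\pi i}\int_{(2)}y^{-w}Q(w)\frac{dw}w,
\]
where $\beta$ runs over $\al_1$, $\al_2$, $(\al_1+\al_2)/2$, $\al_1\pm\al_3$
and $\al_2\pm\al_3$. Then $y^jV^{(j)}(y)\ll q^\ve(1+y)^{-A}$. The functional
equation gives
\begin{equation}\label{eq:AFE}
  L_f(1/2+\al_1)L_f(1/2+\al_2)=I_f(\al_1,\al_2)+X(\al_1)X(\al_2)I_f(-\al_1,-\al_2),
\end{equation}
where
\[
  I_f(\al_1,\al_2)=\frac1{2\pi i}\int_{(1/2+\ve)}
  L_f(1/2+\al_1+w)L_f(1/2+\al_2+w)q^wQ(w)\frac{dw}w .
\]
On this line the Euler factors at $q$ are $1+O(q^{-1})$. Removing them changes
$I_f$ by $O(q^{-1/2+\ve})$, and hence changes $\cM(\al)$ by $O(q^{-1/4+\ve})$,
by the convexity bound for $L_f(1/2+\al_3)$. By Lemma \ref{lem:product}, we may
thus replace $I_f(\al_1,\al_2)$ by
\begin{equation}\label{eq:If}
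  \sum_{q\nmid drn}\frac{\mu^2(d)\chi(d)b(r)\tau(n)\lambda_f(d^2n^2)}
  {d^{1+\al_1+\al_2}\,r\,n^{1/2}}V\Big(\frac{d^2r^2n}q\Big),
\end{equation}
where $b(r)=\sum_{r_1r_2r_3=r}r_1^{-2\al_1}r_2^{-\al_1-\al_2}r_3^{-2\al_2}$.

Multiply \eqref{eq:If} by $\omega_fL_f(1/2+\al_3)$, sum over $f$, and apply
Proposition \ref{prop:first} with $\ell=dn$. The first term of
\eqref{eq:first} contributes
\[
  \frac1{2\pi i}\int_{(2)}Z(\al_1+w,\al_2+w,\al_3;\chi)E_q(w)q^wQ(w)\frac{dw}w,
\]
where $E_q(w)$ is a finite product of Euler factors at $q$. It is holomorphic
and bounded for $\Re w\geq-1/4$, and $E_q(0)=1+O(q^{-1})$. Move the contour to
$\Re w=-1/4+\ve$, where the quotient $L/\zeta$ in \eqref{eq:Z} still converges
absolutely. The poles of the zeta functions are cancelled by $Q$, so the
integral is $Z(\al;\chi)+O(q^{-1/4+\ve})$. The second term of \eqref{eq:first}
and the second term of \eqref{eq:AFE} are treated in the same way. With
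\[
  \mathcal S=\{\emptyset,\{3\},\{1,2\},\{1,2,3\}\},
\]
we obtain
\begin{multline}\label{eq:decomp}
  \cM(\al)=\sum_{S\in\mathcal S}Z(\al^S;\chi)\prod_{j\in S}X(\al_j)\\
  +\cO(\al)+X(\al_1)X(\al_2)\cO(-\al_1,-\al_2,\al_3)+O(q^{-1/4+\ve}).
\end{multline}
Here
\begin{equation}\label{eq:O}
  \cO(\al)=\sum_{q\nmid dr}\frac{\mu^2(d)\chi(d)b(r)}{d^{3/2+\al_1+\al_2-\al_3}\,r}
  \sum_{v\neq0}\frac1q\sum_{q\nmid n}\tau(n)\cL_{D(n)}(1/2+\al_3)W\Big(\frac nq\Big),
\end{equation}
with $D(n)=qv^2+4vdn$ as in Section \ref{sec:shifted}, and
\[
  W(x)=x^{\al_3-1}V(d^2r^2x)\,\Phi_{1/2+\al_3}\Big(1+\frac v{2dx}\Big).
\]
Note that $W$ does not depend on $q$.

\subsection{The off-diagonal terms}\label{subsec:off}

For $x>0$ put $\xi=1+v/(2dx)$, $\rho=\min|\xi\pm1|$ and
$\delta=\min(x,|x+v/(4d)|)$. Since $|\xi+1|\geq2\delta/x$, we have
$|\xi-1|\leq2\rho x/\delta$. Hence $d^j\xi/dx^j\ll\rho\delta^{-j}$ for
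$j\geq1$. As $k\geq4$, Lemma \ref{lem:Phi} gives
\begin{equation}\label{eq:W}
  \delta^jW^{(j)}(x)\ll q^\ve x^{\Re\al_3-1}(1+d^2r^2x)^{-A}
  \min(\rho^{-\ve},\rho^{-7/2+\ve}).
\end{equation}
If $x$ is a positive integer with $\delta\neq0$, then $\rho\geq1/(2dx)$, and
so $W(x)\ll q^\ve(drx)^{-A}|v|^{-3}$. By \eqref{eq:conv}, we may therefore
replace the condition $q\nmid n$ in \eqref{eq:O} by $D(n)\neq0$, at the cost of
$O(q^{-3/4+\ve})$.

Take a smooth partition of unity on $\{x>0:\delta\neq0\}$ whose members are
supported on intervals of length at most $\delta/2$ and have $j$th derivatives
$O(\delta^{-j})$, with $O(1)$ members for each dyadic size of $\delta$. To the
member located at $x$ we apply Proposition \ref{prop:shifted}, with
\[
  N=qx,\qquad Y=q\delta,\qquad \Delta=q|v|\,|v+4dx|.
\]
Up to a factor $(qd|v|(x+\delta^{-1}))^\ve$, the resulting error in
$q^{-1}\sum_n$ is
\begin{equation}\label{eq:piece}
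  \ll q^{-1/4}x^{-1}(1+d^2r^2x)^{-A}\min(1,\rho^{-7/2})
  |v|^{3/4}|v+4dx|^{3/4}(x/\delta)^{1/2}.
\end{equation}
There are two ranges.

If $x\leq|v|/(8d)$, then $\delta=x$, $\rho\geq|v|/(4dx)$ and
$|v+4dx|\asymp|v|$. So \eqref{eq:piece} is
$O(q^{-1/4}|v|^{-2}d^{7/2}x^{5/2}(1+d^2r^2x)^{-A})$. Its sum over dyadic $x$ is
$O(q^{-1/4}|v|^{-2}d^{-3/2}r^{-5})$.

If $x\geq|v|/(8d)$, then $d^2r^2x\geq\max(x,dr^2|v|/8)$, $x^{-1}\leq8d$ and
$|v+4dx|\ll d\delta$. So \eqref{eq:piece} is
$O(q^{-1/4}\delta^{1/4}(dr|v|(1+x))^{-10})$. This is summable over dyadic
$\delta$, because $\delta\leq x$.

In both ranges the sums over $d,r,v$ converge, and they absorb the omitted
$\ve$-powers. We conclude that
\begin{equation}\label{eq:O2}
  \cO(\al)=\sum_{q\nmid dr}\frac{\mu^2(d)\chi(d)b(r)}{d^{3/2+\al_1+\al_2-\al_3}\,r}
  \sum_{v\neq0}\int_0^\infty W(x)M(qx)\,dx+O(q^{-1/4+\ve}).
\end{equation}

\subsection{Identification of the main terms}

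Let $\Psi$ be the set of completely multiplicative functions
$\psi:\bbN\to\{\pm1\}$. Let $\chi^*\in\Psi$ agree with $\chi$ at the primes
$p\neq q$ and have $\chi^*(q)=1$. Consider the connected open set
\[
  \Omega=\{\al\in\bbC^3:|\Re\al_j|<1/100,\ \al_j\neq0,\ \al_i\neq\pm\al_j\ (i\neq j)\}.
\]
Let $\cC$ be the space of functions on $\Omega\times\Psi$ of the form
\[
  C(\al;\psi)=\sum_{m\geq1}c_m(\al)\psi(m),
\]
where the $c_m$ are holomorphic and independent of $q$, and $\sum|c_m|$
converges locally uniformly. Since $L(s,\psi)/\zeta(2s)=\sum\mu^2(m)\psi(m)m^{-s}$,
this space contains
\[
  C_S^*(\al;\psi)=Z(\al^S;\psi)\prod_{j\in S}\frac{\gamma(1/2-\al_j)}{\gamma(1/2+\al_j)}.
\]
Write $\al_S=\sum_{j\in S}\al_j$. The term indexed by $S$ in \eqref{eq:main}
equals $q^{-\al_S}C_S^*(\al;\chi^*)+O(q^{-1})$.

Insert \eqref{eq:SS} and \eqref{eq:M} into \eqref{eq:O2}, and note that
$D(qx)=qv(v+4dx)$. The powers $q^{-\al_i}$ and $q^{-\al_i-\al_3}$ come out, and
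the integrals that remain are
\[
  \int_0^\infty W(x)x^{-\al_i}\,dx,\qquad
  \int_0^\infty W(x)x^{-\al_i}\eta_{v(v+4dx)}|v(v+4dx)|^{-\al_3}\,dx .
\]
They are independent of $q$ and holomorphic on $\Omega$. Splitting them into
the two ranges of \S\ref{subsec:off} and using Lemma \ref{lem:Phi}, we see that
they are $O((dr^2|v|)^{-3})$ locally uniformly on $\Omega$. They are
$O(q^\ve(dr^2|v|)^{-3})$ uniformly for admissible $\al$. So the sum over
$c,d,r,v$ converges absolutely.

By \eqref{eq:nuprop}, $\chi(d)\nu_c(qv^2)=\chi^*(cd)\nu_c(v^2)$ when
$q\nmid cd$. With either of these two coefficients, the terms with $q|cdr$
contribute $O(q^{-1/2+\ve})$. Thus we may use the second coefficient throughout
and drop the condition $q\nmid dr$. This gives
\[
  \cO(\al)=\sum_{i=1}^2\big(q^{-\al_i}A_i(\al;\chi^*)+q^{-\al_i-\al_3}B_i(\al;\chi^*)\big)
  +O(q^{-1/4+\ve})
\]
for some $A_i,B_i\in\cC$. The same four powers of $q$ occur in the other
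off-diagonal term of \eqref{eq:decomp}. Hence there are $C_S\in\cC$ such that
\begin{equation}\label{eq:shape}
  \cM(\al)=\sum_{S\subset\{1,2,3\}}q^{-\al_S}C_S(\al;\chi^*)+O(q^{-1/4+\ve})
\end{equation}
for all admissible $\al$, and $C_S=C_S^*$ for $S\in\mathcal S$.

\begin{lemma}\label{lem:unique}
Let $E_S\in\cC$ for $S\subset\{1,2,3\}$. Suppose that, for each fixed
$\al\in\Omega\cap(i\bbR)^3$,
\[
  \sum_Sq^{-\al_S}E_S(\al;\chi^*)\to0
\]
as $q\to\infty$ through the primes $q\equiv1\pmod4$. Then every $E_S$ is zero.
\end{lemma}

\begin{proof}
Write $E_S=\sum_me_{S,m}(\al)\psi(m)$. Fix $\psi\in\Psi$, and fix
$\al\in(i\bbR)^3$ with rationally independent coordinates. Put
$T(t)=\sum_Se^{-\al_St}E_S(\al;\psi)$, and let $z\geq2$. By quadratic
reciprocity, there is a reduced residue class all of whose large primes $q$
satisfy $q\equiv1\pmod 4$ and $\chi^*(m)=\psi(m)$ for all $m\leq z$. By the
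prime number theorem for this class, the gaps between the logarithms of these
primes tend to zero. As $T$ is uniformly continuous,
\[
  \limsup_{t\to\infty}|T(t)|\leq2\sum_S\sum_{m>z}|e_{S,m}(\al)|.
\]
Letting $z\to\infty$, we find that $T(t)\to0$. The eight exponents $\al_S$ are
distinct and purely imaginary, so $E_S(\al;\psi)=0$ for every $S$. By
continuity this holds on $\Omega\cap(i\bbR)^3$, and by analytic continuation
it holds on $\Omega$.
\end{proof}

So the coefficients in \eqref{eq:shape} are unique. Now $\cM(\al)$ is
symmetric, and the role of the index $3$ can be given to $1$ or to $2$. The
first choice shows that $C_S=C_S^*$ for $S=\{1\}$ and $S=\{2,3\}$. The second
shows the same for $S=\{2\}$ and $S=\{1,3\}$. This proves \eqref{eq:main} for
admissible $\al$.

\subsection{Completion of the proof}\label{subsec:end}

After multiplication by $\prod_jX(\al_j)^{-1/2}$, the main term of
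\eqref{eq:main} is invariant under permutations and sign changes of the
$\al_j$. It has at most simple poles along the hyperplanes $\al_j=0$ and
$\al_i=\pm\al_j$. Each of these is the mirror of a reflection that preserves
the function, so the poles are removable.

Let $\al$ be as in the theorem, and consider $\al+z(1,2,4)$. The nine numbers
in Definition \ref{def:adm} have modulus at least $1/\log q$ unless $z$ lies in
one of nine discs of radius at most $1/\log q$. Some circle $|z|=R$ with
$R\leq20/\log q$ avoids all these discs. The maximum principle, applied to the
difference between $\cM$ and the main term, now gives \eqref{eq:main}.

At $\al=0$, Laurent expansion shows that the main term is a polynomial in
$\log q$ of degree at most six. Its coefficients depend on $q$ only through the
values of $L(s,\chi)$ and its derivatives at $s=3/2$, so they are bounded. With
$y=\frac12\log q$, the term of degree six is $L(3/2,\chi)/\zeta(3)$ times
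\[
  \lim_{\al\to0}\sum_{\epsilon\in\{\pm1\}^3}
  \frac{e^{y\sum_j\epsilon_j\al_j}}{\prod_{i\leq j}(\epsilon_i\al_i+\epsilon_j\al_j)}
  =\det\begin{pmatrix}y&1&0\\y^3/6&y^2/2&y\\y^5/120&y^4/24&y^3/6\end{pmatrix}
  =\frac{y^6}{45}.
\]
The first equality follows by multiplying the numerator and denominator of each
term by the Vandermonde determinant in the $\epsilon_j\al_j$. The columns of
the matrix are the first Taylor coefficients, in $z^2$, of $z^{-1}\sinh(yz)$,
$\cosh(yz)$ and $z\sinh(yz)$. Since $45\cdot2^6=2880$, this gives
\eqref{eq:central}.

\section{Proof of Theorem \ref{thm:mixed}}\label{sec:thm2}

By Rankin--Selberg theory \cite{JPSS}, the function
$q^s\gamma_g(s)L(s,\sym^2f\otimes g)$ is entire and satisfies a functional
equation under $s\mapsto1-s$. Here
\[
  \gamma_g(s)=\prod_{j=1}^3\Gamma_\bbC(s+m_j/2),\qquad
  (m_1,m_2,m_3)=(2k+k'-3,\ |2k-k'-1|,\ k'-1).
\]
The local root number at $q$ is the square of the normalized Gauss sum of
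$\chi$, which is $1$. The global root number is therefore $\prod_ji^{m_j+1}$,
in agreement with the introduction. When it is $+1$,
\[
  L(1/2,\sym^2f\otimes g)=\frac2{2\pi i}\int_{(1/2+\ve)}
  L(1/2+w,\sym^2f\otimes g)q^wQ(w)\frac{dw}w,
\]
where now $Q(w)=e^{w^2}\gamma_g(1/2+w)/\gamma_g(1/2)$.

We remove the Euler factor at $q$ as in \S\ref{subsec:diag}. For $p\neq q$, we
apply Lemma \ref{lem:product} with $T_1,T_2$ equal to $p^{-1/2-w}$ times the
Satake parameters of $g$. Up to $O(q^{-1/2+\ve})$, the central value is then
twice the sum \eqref{eq:If} with $\al_1=\al_2=0$, with $\lambda_g(n)$ in place
of $\tau(n)$, and with $b(r)$ the $r$th coefficient of $L(s,\sym^2g)$.

Let $|\al_3|=1/\log q$. Multiply by $\omega_fL_f(1/2+\al_3)$ and apply
Proposition \ref{prop:first}. The estimates of \S\ref{subsec:off} hold without
change, now using Proposition \ref{prop:shifted} with $a=\lambda_g$. Since
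$M=0$, the whole off-diagonal is $O(q^{-1/4+\ve})$. In the two diagonal terms,
the function $Z$ under the integral is replaced by
\[
  \zeta(1+2z)L(1+2w,\sym^2g)L(1+z+w,g)\frac{L(3/2+z+2w,\chi)}{\zeta(3+2z+4w)},
  \qquad z=\pm\al_3,
\]
which is holomorphic for $\Re w\geq-1/4+\ve$. Moving the contour to this line,
we get
\begin{multline*}
  \sum_{f\in\cH}\omega_fL_f(1/2+\al_3)L(1/2,\sym^2f\otimes g)\\
  =2\zeta(1+2\al_3)h(\al_3)+2X(\al_3)\zeta(1-2\al_3)h(-\al_3)+O(q^{-1/4+\ve}).
\end{multline*}
The main term is holomorphic at $\al_3=0$, where its value is the main term of
\eqref{eq:mixed}. The maximum principle gives \eqref{eq:mixed}. Finally,
$L(1,g)$ and $L(1,\sym^2g)$ are non-zero, so $|h(0)|\gg1$, while $h'(0)\ll1$.
The sum in \eqref{eq:mixed} is therefore non-zero for large $q$, which proves
the last assertion of Theorem \ref{thm:mixed}.

\end{document}
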